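\documentclass{article}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\GVD}{\textsc{Genus Vertex Deletion}}

\title{Deleting vertices to a surface in time single-exponential\\ in both genus and solution size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that decides in time $2^{\Oh(g+k)}n^{\Oh(1)}$ whether an $n$-vertex graph can be made embeddable in a given surface of Euler genus $g$ by deleting at most $k$ vertices. The surface may be orientable or not, and all hidden constants are absolute. This improves the bound $2^{C_gk^2\log k}n^{\Oh(1)}$ of Kociumaka and Pilipczuk~\cite{KP}, in which $C_g$ is an unspecified function of $g$. For $k=0$, the algorithm computes the orientable genus of a graph in time single-exponential in the genus. The main ingredient is a Whitney-type theorem: after a polynomial-time normalization, any embedding of the input graph, of Euler genus $h$, can be turned into a solution by changing only $\Oh(g+h+k)$ corners.
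\end{abstract}

\section{Introduction}

Two standard measures of nonplanarity are the genus of a graph and the number of vertices that must be deleted to make it planar. The \GVD{} problem combines them. Its input is a graph $G$, a surface $\Sigma$ of Euler genus $g$, an integer $k$, and a possibly empty set $U$ of undeletable vertices. A \emph{deletion set} is a set $S\subseteq V(G)$ such that $G-S$ embeds in $\Sigma$. A \emph{solution} is a deletion set of size at most $k$ that avoids $U$. If only the Euler genus is prescribed, it suffices to try one orientable and one nonorientable surface.

For the sphere, the algorithms of Marx and Schlotter~\cite{MS} and Kawarabayashi~\cite{Kaw} were followed by the $2^{\Oh(k\log k)}n$-time algorithm of Jansen, Lokshtanov, and Saurabh~\cite{JLS}. For other surfaces, Kociumaka and Pilipczuk~\cite{KP} obtained time $2^{C_gk^2\log k}n^{\Oh(1)}$ and asked whether the planar bound can be matched for each fixed $g$. Later algorithms cover all minor-closed classes~\cite{SST,MSST,GSW} or more general modifications~\cite{MST}, with higher powers of $k$ in the exponent. Single-exponential algorithms are known for minor-closed classes that exclude a planar graph~\cite{FLMS,Kim}.

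The case $k=0$ is the NP-hard problem of computing the genus~\cite{Tho}. Mohar~\cite{Moh} solved it in linear time for every fixed surface. Kawarabayashi, Mohar, and Reed~\cite{KMR} announced a singly exponential dependence on $g$. We know of no full version of that extended abstract, and its bounded-treewidth routine could not be reconstructed in~\cite{KP}.

Our main result is single-exponential in the two parameters together.

\begin{theorem}\label{thm:main}
\GVD{} can be solved deterministically in time $2^{\Oh(g+k)}n^{\Oh(1)}$, with absolute constants. If a solution exists, the algorithm returns a solution $S$ and an embedding of $G-S$ in $\Sigma$.
\end{theorem}

In particular, the orientable genus and the nonorientable genus can each be computed in time $2^{\Oh(g)}n^{\Oh(1)}$, where $g$ is the answer. The theorem also covers edge deletion: subdivide every edge and make the original vertices undeletable. The parameter dependence is better than the one asked for in~\cite{KP}, but we do not achieve the linear dependence on $n$ that was also requested there.

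The algorithms of~\cite{JLS,KP} reduce the treewidth and then build partial embeddings by dynamic programming. The second step has a superexponential conditional lower bound~\cite{Pil}. We instead embed the \emph{whole} graph in a somewhat larger surface and edit that embedding. Most of the paper is devoted to the editing step.

\begin{theorem}\label{thm:embedded}
Given an instance of \GVD{} with $G$ connected, and an embedding of $G$ of Euler genus $h$, one can find a solution with its embedding, or conclude that none exists, in time $2^{\Oh(g+h+k)}n^{\Oh(1)}$.
\end{theorem}

We prove that, after normalization, only $\Oh(g+h+k)$ corners of the given embedding need to change (Theorem~\ref{thm:rigid}). This is related to Whitney's uniqueness theorem~\cite{Whi} and to the work of Mohar and Robertson on polyhedral embeddings~\cite{MR}, but it assumes nothing about $3$-connectivity or face-width. The sets of corners of this size fall into single-exponentially many types. We find one set of each type and compute the best way to change it.

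The second ingredient provides the embedding of the whole graph.

\begin{theorem}\label{thm:four}
If $G$ has four pairwise disjoint deletion sets, each of size at most $k$, then the Euler genus of $G$ is $\Oh(g+k)$.
\end{theorem}

Three sets do not suffice, as $K_{3,t}$ shows.

Let us derive Theorem~\ref{thm:main} from these two statements. Joining components by bridges does not change the deletion sets, so we may assume connectivity whenever it is needed. For $k=0$, start from a spanning tree and insert the other edges one at a time. An insertion raises the Euler genus of the current embedding by at most two. Theorem~\ref{thm:embedded} then either restores an embedding in $\Sigma$ or rejects. In particular, a graph of Euler genus at most $h$ can be embedded in the nonorientable surface of Euler genus $h+1$ in time $2^{\Oh(h)}n^{\Oh(1)}$.

For general $k$ we nest iterative compression~\cite{RSV} four times. An instance of level $j$ comes with $j$ pairwise disjoint deletion sets contained in $U$, each exceeding the original budget by at most one. At level $4$, Theorem~\ref{thm:four} and the case $k=0$ give an embedding of Euler genus $\Oh(g+k+1)$, and we apply Theorem~\ref{thm:embedded}. At level $j<4$, we test whether $G[U]$ embeds in $\Sigma$, and then add the remaining vertices one at a time while maintaining a solution $S$. When $v$ is added, $X=S\cup\{v\}$ is a deletion set. We try every possible intersection $Y$ of $X$ with a new solution: we delete $Y$, decrease the budget by $|Y|$, and add $X\setminus Y$ to $U$. This gives an instance of level $j+1$. At most $(2^{k+1}n)^4$ instances of level $4$ arise, which proves Theorem~\ref{thm:main}.

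\medskip
Section~\ref{sec:prelim} lists the results we quote, and Section~\ref{sec:emb} develops operations on embeddings. Section~\ref{sec:rigid} bounds the number of corners that change. Theorems~\ref{thm:embedded} and~\ref{thm:four} are proved in Sections~\ref{sec:algo} and~\ref{sec:four}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and surfaces}

The input graph is simple. Auxiliary graphs may have loops and parallel edges, and isolated vertices are ignored. We refer to~\cite{MT} for graphs on surfaces. From now on, \emph{genus} means Euler genus, summed over components. Homology is taken over $\F$.

We use two consequences of Euler's formula. First, a simple bipartite graph of genus $g$ on $n$ vertices has at most $2n+2g$ edges. Second, cut a surface of genus $h$ along disjoint two-sided simple closed curves, and form the \emph{adjacency graph}, with a node for each part and an edge for each curve. Its cycle rank is at most $h/2$.

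\subsection{Planar graphs}

For a set $E'$ of edges of an embedded graph, a \emph{mixed corner} is an angle between two consecutive edges at a vertex, exactly one of which is in $E'$. We need the following results.

\begin{description}
\item[(P1)] From an $n$-vertex planar graph one can delete $\Oh(n/\sqrt r)$ vertices so that every component has at most $r$ vertices~\cite{LT}.
\item[(P2)] Deleting every $t$-th breadth-first layer of a planar graph, with any offset, leaves a graph of treewidth $\Oh(t)$~\cite{Bak,RS3}.
\item[(P3)] Given a plane graph of treewidth $t$, one can compute in polynomial time a rooted binary tree whose leaves are its edges, such that the set of edges below any node has $\Oh(t+1)$ mixed corners. This is an optimal carving of the medial graph, whose width is twice the branchwidth~\cite{ST}.
\item[(P4)] There are $2^{\Oh(m)}$ rooted plane maps with $m$ edges~\cite{Tut63}.
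\item[(P5)] A $2$-connected loopless graph with at least three edges has an \emph{SPQR tree}~\cite{Tut66,DT}. Each node has a \emph{skeleton} with at least three edges, which is a cycle, a bond, or a simple $3$-connected graph. No two bonds are adjacent. Each edge of the graph lies in exactly one skeleton, and the skeletons containing a given vertex form a subtree. Each tree edge divides the graph into two sides sharing two vertices. In every plane embedding, these sides are separated by a closed curve that meets the graph only in the two vertices. A plane embedding induces plane embeddings of the skeletons, and for a $3$-connected skeleton this embedding is unique up to reflection~\cite{Whi}.
\end{description}

\section{Embeddings and operations on them}\label{sec:emb}

\subsection{Pairings}

As in~\cite{KP}, every edge carries four \emph{flags}, one for each choice of an end and a side. The involution $\theta$ changes the end, and $\sigma$ changes the side.

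\begin{definition}[pairing]
A \emph{pairing} $\phi$ of a graph is a perfect matching of its flags in which matched flags lie at the same vertex. Its pairs are \emph{corners}. A vertex is \emph{broken} if its flags form more than one orbit of $\langle\sigma,\phi\rangle$. An \emph{embedding} is a pairing with no broken vertex.
\end{definition}

A pairing describes a ribbon graph whose vertices are the orbits of $\langle\sigma,\phi\rangle$ and whose \emph{faces} are the orbits of $\langle\theta,\phi\rangle$. Capping the faces with discs gives a possibly disconnected surface $\Sigma_\phi$. Its genus, also called the genus of $\phi$, is
\[
\#\text{edges}-\#\text{vertex orbits}-\#\text{faces}+2\cdot\#\text{components}.
\]
It equals the rank of the intersection form on the cycles of the ribbon graph, and deleting edges cannot increase it. A pairing is orientable if and only if its flags can be given signs that are reversed by each of $\theta,\sigma,\phi$.

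We say that $\phi$ \emph{fits} a surface $\Sigma$ of genus $g$ if its ribbon graph can be drawn in $\Sigma$. For orientable $\Sigma$, this means that $\phi$ is orientable and has genus at most $g$. For nonorientable $\Sigma$, it means that $\phi$ has genus less than $g$, or is nonorientable of genus $g$. If $\phi$ fits $\Sigma$, then so does every ribbon graph drawn in $\Sigma_\phi$.

\subsection{Changing a set of corners}

Fix an embedding $\phi$ of $G$. Its \emph{radial graph} $R$ has a node for each vertex and each face, and an edge for each corner. It is embedded in $\Sigma_\phi$, with one face for each edge of $G$. We regard a set $T$ of corners as a subgraph of $R$.

\begin{definition}[re-pairings, wedges, pieces]
A \emph{re-pairing} of $T$ is a pairing that contains all corners of $\phi$ outside $T$. The flags in the corners of $T$ are \emph{free}. A \emph{wedge} is a path between two free flags that alternates between $\sigma$ and corners outside $T$. A \emph{strand} is defined in the same way with $\theta$ in place of $\sigma$. Wedges and strands alternate along closed \emph{circles}. The \emph{pieces} are the regions of $\Sigma_\phi\setminus T$.
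\end{definition}

Thus a wedge is an interval of edges around a vertex, and a strand is an interval of a facial walk. A piece is a surface whose boundary components are circles; we identify it with the subgraph of $G$ drawn in it. A re-pairing keeps all pieces intact and only rearranges the wedges around the vertices.

The \emph{frame} $\Gamma$ of $T$ is a bipartite graph. Its nodes are the circles and the vertices that have a corner in $T$, and its $|T|$ edges are the wedges. Every re-pairing gives a pairing of $\Gamma$, in which the strands serve as the corners at the circle nodes. This amounts to replacing each piece by one disc per circle, so it does not increase the genus.

\subsection{Splitting vertices}

To \emph{split} at a set $K$ of corners is to apply the re-pairing of $K$ that matches the two ends of every wedge. To \emph{shatter} a vertex set $S$ is to split at all corners at $S$. Shattering produces $G-S$ together with some pendant and isolated edges, which do not affect embeddability. The next lemma shows that much less splitting has the same effect.

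\begin{lemma}\label{lem:split}
Let $\phi$ be an embedding of genus $h$ of a connected graph, let $S$ be a vertex set, and let $\phi'$ be a re-pairing of a set $T$ of corners at vertices outside $S$. Suppose that $\phi'$ fits $\Sigma$ after shattering $S$. Then one can find in polynomial time a set $K$ of at most $2|S|+4|T|+2h$ corners at $S$ such that $\phi'$ fits $\Sigma$ after splitting at $K$.
\end{lemma}

\begin{proof}
Start with all corners at $S$, and remove single corners from $K$ as long as the result fits $\Sigma$. We may assume that the final $K$ is nonempty. We take strands and pieces with respect to $T\cup K$.

No face of $\phi$ has a corner $c\in K$ as its only corner in $T\cup K$. Otherwise one strand joins the two flags of $c$. If these flags lie at different copies of their vertex, we can pull the copies together along the strand, and if not, splitting at $c$ has no effect. Either way $c$ could be removed.

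Next, a disc piece with all its wedges at $S$ becomes a planar component after splitting. Unless it is the only piece, some $c\in K$ has exactly one flag in it. We could then redraw this component next to the other flag of $c$ and remove $c$. Hence there are at most $|T|+1$ disc pieces.

The graph $T\cup K$ therefore has at most $|S|+2|T|+|K|/2$ nodes. Among the pieces, only discs have positive Euler characteristic, so
\[
2-h\le (|S|+2|T|+|K|/2)-(|T|+|K|)+(|T|+1).
\]
This gives the bound.
\end{proof}

Taking $T=\emptyset$ and $\Sigma$ the sphere in each component, we obtain the following.

\begin{corollary}\label{cor:split}
If an embedding of genus $h$ has genus $0$ after deleting a vertex set $Y$, then it has genus $0$ after splitting at most $2|Y|+2h$ corners at $Y$. These corners can be found in polynomial time.
\end{corollary}

\subsection{Planarizing sets}

We need a weighted form of the planarization theorem of Djidjev and Venkatesan~\cite{DV}; see also~\cite{Epp}.

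\begin{lemma}\label{lem:planarize}
Given an embedded graph of genus $h$ with nonnegative vertex weights $w$, one can find in polynomial time a vertex set $Z$ with $w(Z)\le3\sqrt h\,\|w\|_2$ whose deletion leaves an embedding of genus $0$.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality we may assume that the graph is connected. We may also assume $h>0$ and $w\ne0$. Take a shortest-path tree, and let $d(v)$ be the weight of the path from the root to $v$, including both ends. Put $\Delta=\|w\|_2/\sqrt h$ and $t_i=a+i\Delta$ for $i\in\mathbb Z$. Let $Z_1$ consist of the vertices $v$ with $d(v)-w(v)<t_i\le d(v)$ for some $i$. For uniformly random $a\in[0,\Delta)$, its expected weight is at most $\|w\|_2^2/\Delta$. Only polynomially many sets $Z_1$ arise, and we choose the lightest.

Let $V_i=\{v:d(v)-w(v)<t_i\}$, and call $V_i\setminus V_{i-1}$ the $i$-th \emph{slab}. Each $V_i$ is closed under taking parents, and every edge that avoids $Z_1$ stays within a slab. Let $A_i$ be the space of homology classes of cycles on $V_i$. Choose $\dim A_i-\dim A_{i-1}$ fundamental cycles on $V_i$ that generate $A_i$ together with $A_{i-1}$, and delete their vertices in the $i$-th slab. Outside $Z_1$ this costs at most $2\Delta$ per cycle, and at most $h$ cycles are chosen in all. Together with $Z_1$, the deleted vertices weigh at most $\|w\|_2^2/\Delta+2h\Delta=3\sqrt h\,\|w\|_2$.

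A surviving cycle in the $i$-th slab has its class in $A_i$, and it is disjoint from a set of cycles that generates $A_i$. So the intersection form vanishes on the surviving cycles.
\end{proof}

\subsection{Normal embeddings}

An embedding can be far from all optimal ones. For example, draw the two rims of a prism as parallel curves on the torus, and put the rungs alternately in the two annuli between them. To reach the plane embedding, about half of the rungs must move. We now remove this obstruction.

A \emph{short noose} is a cycle of length $2$ or $4$ in the radial graph, viewed as a closed curve through one or two vertices. A \emph{tube} is a region bounded by two short nooses that has one of two forms. It is either an annulus, or an annulus in which one crossing arc has been contracted to a vertex common to both nooses.

\begin{definition}[fold, normal embedding]
A \emph{fold} consists of $20$ noncontractible short nooses, no two of which share a face or have the same vertex set, subject to two conditions.
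\begin{enumerate}
\item Two of them, $\gamma$ and $\gamma'$, bound a tube that contains the others.
\item The subgraph drawn in this tube stays planar when we add a vertex $\ell$ adjacent to the vertices of $\gamma$, a vertex $\ell'$ adjacent to the vertices of $\gamma'$, and the edge $\ell\ell'$.
\end{enumerate}
An embedding is \emph{normal} if it has no fold.
\end{definition}

\begin{lemma}\label{lem:normal}
Given an embedding of a connected graph, one can compute in polynomial time a normal embedding of no larger genus.
\end{lemma}

\begin{proof}
A fold can be found by exhaustive search and planarity testing. Take a plane drawing of the graph in the second condition, and remove neighborhoods of the stars at $\ell$ and $\ell'$. This shows how to redraw the content of the tube so that some arc from $\gamma$ to $\gamma'$ inside the tube avoids the graph. We do so, and repeat. If the new drawing is not cellular, the genus of its embedding is smaller, and we pass to the smaller surface.

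Suppose that it is cellular. Let $\nu$ be the largest size of a family of noncontractible short nooses, no two of which share a face or have the same vertex set. We claim that $\nu$ has decreased. Take a largest family in the new embedding. At most $4$ members use a face through which $\gamma$ or $\gamma'$ passes, and at most $10$ have all their vertices on $\gamma\cup\gamma'$. Discard them.

A remaining member with a vertex in the interior of the tube would lie in the tube and avoid the arc, so it would be contractible. Hence each remaining member has a vertex outside the tube and uses only faces outside it. It is therefore also a noncontractible short noose of the old embedding. Adding the $20$ nooses of the fold gives a larger family in the old embedding, as claimed.

Since $\nu$ is at most the number of faces, the number of rounds is polynomial.
\end{proof}

\section{Few corners change}\label{sec:rigid}

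Call a re-pairing \emph{$S$-admissible} if it matches the two ends of every wedge at $S$ and breaks no vertex outside $S$. If such a re-pairing fits $\Sigma$, then $S$ is a deletion set. In this section we prove the following converse.

\begin{theorem}\label{thm:rigid}
Let $\phi$ be a normal embedding of genus $h$ of a connected graph $G$. If $G-S$ embeds in a surface $\Sigma$ of genus $g$, then some set of $\Oh(g+h+|S|)$ corners of $\phi$ has an $S$-admissible re-pairing that fits $\Sigma$.
\end{theorem}

We may assume $h\ge1$. Put $p=g+h+|S|$. Shatter $S$, obtaining a graph $H$ with an embedding $\phi_0$ of genus at most $h$. Among the embeddings of $H$ that fit $\Sigma$, let $\phi_1$ have the most corners in common with $\phi_0$. Let $T$ be the set of corners of $\phi_0$ that are not corners of $\phi_1$, and let $N=|T|$. None of these corners is at a copy of a vertex of $S$, since such copies are leaves. By Lemma~\ref{lem:split}, it suffices to prove that $N=\Oh(p)$.

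Throughout the section, wedges, circles, pieces, and the frame $\Gamma$ refer to $\phi_0$ and $T$. We also write $\phi_0,\phi_1$ for the two embeddings of $\Gamma$. The plan is as follows.
\begin{enumerate}
\item We mark $\Oh(p)$ wedges that record the topology of the pieces and the position of $S$.
\item We show that a part of $\Gamma$ that is plane in both embeddings has size linear in its number of marks.
\item If $N/p$ is large, we cut most of $\Gamma$ into such parts with few new marks, a contradiction.
\end{enumerate}

\subsection{Improvements and marks}

An \emph{improvement} is a re-pairing of $T$ that is an embedding of $H$, fits $\Sigma$, and contains a corner of $T$. By the choice of $\phi_1$, there is none. All drawings below keep the pieces intact.

\begin{lemma}\label{lem:move}
Let $M$ be a union of pieces.
\begin{enumerate}
\item[(a)] Suppose that $M$ meets the rest of $H$ in at most two vertices and is drawn in a disc with these vertices on the boundary. Then no corner of this drawing inside the disc belongs to $T$.
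\item[(b)] If $M$ meets the rest of $H$ in exactly one vertex, then it has no plane drawing.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), erase $M$ from $\Sigma_{\phi_1}$. If $M$ contains a path between two shared vertices, insert the disc along the place where this path was drawn. Otherwise insert each component of $M$ separately, between two wedges at its shared vertex, or anywhere in a face if it has none. If a corner inside the disc belonged to $T$, this would be an improvement.

For (b), some corner $\{a,a'\}\in T$ at the shared vertex has $a$ in $M$ and $a'$ outside $M$. Open the plane drawing of $M$ at the corner containing $a$. Erase $M$ from $\Sigma_{\phi_1}$, and insert this drawing with $a$ next to $a'$. This is an improvement.
\end{proof}

A face of $\phi_0$ is \emph{special} if it contains a copy of a vertex of $S$. All other faces of $\phi_0$ are faces of $\phi$.

\begin{lemma}\label{lem:marks}
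Only $\Oh(p)$ circles bound pieces that are not discs. Only $\Oh(p)$ special faces belong to components of $H$ that have a corner in $T$.
\end{lemma}

\begin{proof}
Cutting $\Sigma_{\phi_i}$ along the circles gives the pieces and one further surface, a \emph{core}, for each component of $\Gamma$. The adjacency graph $J$ is the same for $i=0,1$, and its cycle rank is at most $h/2$. All but at most $g+h$ cores have genus $0$ in both versions.

Suppose that more than $h/2$ cores have genus $0$ in both versions. For each of them, orient both versions, and record the set of circles on which the two orientations induce different directions. The edge space of $J$ modulo its cut space has dimension at most $h/2$. Hence, for some nonempty family of these cores, the recorded sets sum to a cut of $J$. Replace $\phi_1$ by $\phi_0$ in these cores. This preserves the components and the Euler characteristic. It also preserves orientability, because a cut is compensated by reversing the orientations on one side of it. We obtain an improvement. Thus there are $\Oh(p)$ cores.

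By the bound on the cycle rank of $J$, the pieces with at least two circles have $\Oh(p)$ circles in total. At most $h$ pieces have positive genus. This proves the first claim.

By Lemma~\ref{lem:move}(a), every component of $H$ with a corner in $T$ has positive genus in $\phi_0$, so there are at most $h$ of them. Draw the ribbon graph of $H$ in $\Sigma_\phi$. Each special face is a curve between a component of $H$ and one of at most $|S|$ complementary regions containing a vertex of $S$. The cycle rank bound for these curves gives the second claim.
\end{proof}

We place $\Oh(p)$ \emph{initial marks} on wedges. First, mark one wedge of every circle that bounds a piece other than a disc. Then consider each special face counted in the lemma. If it has a corner in $T$, mark a wedge next to that corner. Otherwise mark a wedge of the piece containing it.

\begin{definition}[plane part]
A \emph{plane part} is a connected graph $K$ obtained from $\Gamma$ by deleting wedges and splitting circle nodes, together with two plane embeddings $\psi_0,\psi_1$ and a set of marked wedges. We require that:
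\begin{enumerate}
\item $\psi_0$ and $\psi_1$ agree at the circle nodes;
\item all initial marks are kept;
\item for $i=0,1$, every corner of $\psi_i$ next to an unmarked wedge, at either of its ends, is a corner of $\phi_i$.
\end{enumerate}
A set of circle nodes is \emph{clean} if none of their wedges is marked.
\end{definition}

A node whose wedges in $K$ are all unmarked has no other wedges in $\Gamma$. In particular, a clean circle node represents a whole piece, and this piece is a disc. We keep the word \emph{vertex} for those nodes that are vertices of $H$.

To apply (P5), we turn $K$ into a graph $K^*$ in which the circles are rigid. A clean circle with exactly two wedges, at distinct vertices, is a \emph{digon}; it becomes a single edge. Any other circle, with $d$ wedges, becomes a wheel with $3d$ rim nodes. Each of its wedges becomes three edges from its vertex to three consecutive rim nodes. Both embeddings of $K$ give plane embeddings of the same graph $K^*$. A wheel together with its attached vertices is $3$-connected. So it lies in one block and in one $3$-connected skeleton, and none of the added nodes is a cut node or belongs to a separating pair of a block.

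\subsection{Chains}

A \emph{cut} of a plane part divides its circle nodes into two sides that, in both embeddings, are separated by a short noose through the same one or two vertices. A \emph{chain} is a nested sequence of cuts $\gamma_0,\dots,\gamma_{23}$ with distinct vertex sets such that:
\begin{itemize}
\item all circles between $\gamma_0$ and $\gamma_{23}$ are clean;
\item between any two consecutive cuts there is a vertex that lies on neither;
\item either every cut has one vertex, or every cut has two vertices and $K^*$ is $2$-connected.
\end{itemize}

\begin{lemma}\label{lem:chain}
No plane part contains a chain.
\end{lemma}

\begin{proof}
Fix $a<b$. Let $M$ be the part of $K^*$ between $\gamma_a$ and $\gamma_b$, including the vertices of both cuts. It has an inner vertex, and the corners of $\psi_0$ at this vertex belong to $T$. We therefore get an improvement if we can redraw $M$ in $\Sigma_{\phi_1}$ as it is drawn in $\psi_0$.

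We first check that $M$ is connected. This is clear for one-vertex cuts. For two-vertex cuts, $M$ contains two disjoint paths from $\gamma_a$ to $\gamma_b$, and every component of $M$ contains one of them. Suppose that there are two components. The one with an inner vertex meets the rest of $K^*$ in two vertices, and the rest contains a path between them. So $\psi_0$ draws this component in a disc, contrary to Lemma~\ref{lem:move}(a). Note also that if the cuts share a vertex $u$, then $M-u$ is connected, since $u$ is not a cut node of $K^*$.

In $\psi_i$, the two nooses bound a tube that contains $M$. A \emph{channel} is a face that meets both nooses. Since $M$ is clean, every face of $\psi_i$ inside the tube is a face of $\phi_i$. Likewise, every interval of a facial walk that lies in $M$ is an interval of a facial walk of $\phi_i$. This has two consequences.

\begin{enumerate}
\item[(i)] \emph{If $\psi_i$ has no channel, then $\Sigma_{\phi_i}$ contains a copy of the tube that holds $M$ and no other edge.} Indeed, each region of the tube minus $M$ is either a face inside the tube, or a disc between an arc of a noose and an interval of a facial walk. A region of the second kind can be placed in $\Sigma_{\phi_i}$ as a thin strip along that interval.

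\item[(ii)] \emph{If $\psi_i$ has a channel, then $\Sigma_{\phi_i}$ contains a disc that holds $M$ and no other edge, with the vertices of both cuts on its boundary.} Indeed, everything outside $M$ now lies in a single face of $M$. It attaches to each vertex of the cuts in one corner of that face; for a shared vertex $u$ this uses the connectivity of $M-u$. The disc consists of $M$, its other faces, and a thin collar.
\end{enumerate}

In (ii), the cyclic order of the boundary vertices does not depend on $i$, up to reversal. This needs an argument only if there are four of them. Then the two vertices of each cut are consecutive, and the two disjoint paths in $M$ do not cross, which determines the order.

If $\psi_1$ has no channel, we replace the content of the tube in $\Sigma_{\phi_1}$ by the content of the tube of $\psi_0$. This is possible because each boundary noose carries at most two vertices. If both embeddings have a channel, we replace the content of one disc by that of the other. Both cases give an improvement. Hence, for all $a<b$, the embedding $\psi_1$ has a channel and $\psi_0$ has none.

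It follows that in $\psi_0$ no two nooses of the chain share a face. Every face that meets the tube between $\gamma_1$ and $\gamma_{22}$ lies between $\gamma_0$ and $\gamma_{23}$, so it is a face of $\phi_0$. Because of the initial marks, neither these faces nor the faces within the pieces of the tube are special. Thus this tube, with its nooses, is also present in the embedding $\phi$ of $G$.

Suppose that some $\gamma_j$ with $2\le j\le21$ bounds a disc in $\Sigma_\phi$. The noose passes through corners of $T$, so the part of $H$ in the disc is a union of pieces. The disc contains one of the two segments of the tube adjacent to $\gamma_j$, and hence an inner vertex of that segment. This contradicts Lemma~\ref{lem:move}(a).

So $\gamma_2,\dots,\gamma_{21}$ are noncontractible. The channel of $\psi_1$ between $\gamma_2$ and $\gamma_{21}$ gives the planarity condition in the definition of a fold. These nooses thus form a fold, although $\phi$ is normal.
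\end{proof}

\subsection{Plane parts are small}

\begin{lemma}\label{lem:plane}
A plane part with $b$ marked wedges has $\Oh(b+1)$ wedges.
\end{lemma}

\begin{proof}
Consider the block tree of $K^*$. If there are at least two blocks, then every leaf block has a marked wedge, by Lemma~\ref{lem:move}(b). A long path of tree nodes of degree two, with all blocks clean, would give a chain: take every second cut vertex. So there are $\Oh(b+1)$ blocks.

The blocks at a cut vertex do not cross in a plane embedding. Hence only $\Oh(b+1)$ corners of $\psi_0$ and $\psi_1$ lie between different blocks. After we mark the wedges next to these corners, every block is a plane part. We may therefore assume that $K^*$ is $2$-connected and has at least three edges.

Consider its SPQR tree. The side cut off at a leaf is drawn by $\psi_0$ in a disc with two boundary vertices. Suppose that this side is clean. As it is not a single digon, it has an inner vertex or two wedges at one boundary vertex. Either way a corner of $T$ lies inside the disc, contrary to Lemma~\ref{lem:move}(a). So the tree has $\Oh(b+1)$ leaves.

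A long path of tree nodes of degree two, with no marked wedge in their skeletons, would again give a chain. Indeed, a given pair of vertices belongs to at most two edges of the path, because no two bonds are adjacent. If we take every twentieth edge, then more than six different pairs occur between consecutive cuts, so some vertex between them lies on neither. Hence the tree has $\Oh(b+1)$ nodes.

Each tree edge has four mixed corners. So all but $\Oh(b+1)$ corners of $\psi_0$ at vertices join unmarked wedges and lie between two consecutive edges of one skeleton. We show that there is no such corner $c$. Note that $c$ would belong to $T$.

If the skeleton is a cycle or a bond, then $c$ lies between two digons in series or in parallel. Their union contradicts Lemma~\ref{lem:move}(a).

If the skeleton is $3$-connected, then the same two edges are consecutive at this vertex in $\psi_1$. For an edge leading to a wheel, the edge determines which flag of the wedge is used. A digon may use its other flag, but a digon is a disc with two wedges and can be reflected in place. After at most two such reflections, $c$ is a corner of the modified $\phi_1$. This is an improvement.

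The number of wedges equals the number of corners at vertices, and the lemma follows.
\end{proof}

\subsection{Cutting the frame into plane parts}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $\varepsilon>0$ be a small absolute constant, and suppose that $N/p$ is sufficiently large in terms of $\varepsilon$. The constants hidden in $\Oh(\cdot)$ do not depend on $\varepsilon$. We modify $\Gamma$ and its two embeddings in several steps. Whenever a new corner appears in either embedding, we mark the wedges next to it.

\paragraph{Hubs and blobs.}
Put $r(D)=\lceil D/\varepsilon\rceil^2$, $D_0=3$, and $D_{j+1}=r(D_j)/\varepsilon$. The degrees of the vertices in $\Gamma$ sum to $N$. So for some $j\le1/\varepsilon$, the vertices with degree in $(D_j,D_{j+1}]$ have at most $\varepsilon N$ wedges in total. Delete these wedges, and write $D=D_j$ and $r=r(D)$. The vertices of degree greater than $D_{j+1}$ are the \emph{hubs}. Their set $Y$ has size at most $\varepsilon N/r$.

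Temporarily expand every circle node into a path whose nodes carry one wedge each. We can do this in the same way in both embeddings. Outside $Y$, all degrees are now at most $D$. Apply Lemma~\ref{lem:planarize}, with unit weights, to both embeddings of the graph without $Y$, and then apply (P1). Delete the edges of that graph at the selected nodes. Their number is
\[
D\cdot\Oh(\sqrt{pN}+N/\sqrt r)=\Oh(\varepsilon N).
\]
Contract the surviving path edges, and call the resulting graph $\Gamma'$.

Both embeddings of $\Gamma'-Y$ have genus $0$. A \emph{blob} is a component of $\Gamma'-Y$ together with its wedges to hubs. Each blob has at most $r$ wedges.

\paragraph{Tame blobs.}
For each $i\in\{0,1\}$ separately, use Corollary~\ref{cor:split} to split the hubs into $\Oh(|Y|+p)$ copies so that the $i$-th embedding of $\Gamma'$ becomes plane. So far there are $\Oh(\varepsilon N)$ marks.

Call a blob \emph{tame} if, for both $i$, it is adjacent to at most two copies, and if there are two, then they lie on a common face of the plane graph formed by the blob and these copies. By planarity, $\Oh(|Y|+p)$ blobs are adjacent to three or more copies. Also, $\Oh(|Y|+p)$ pairs of copies occur as neighborhoods of blobs. If two blobs have the same pair as their neighborhood, then each provides a path that witnesses the common face for the other. So only $\Oh(|Y|+p)$ blobs are not tame, and they have $r\cdot\Oh(|Y|+p)=\Oh(\varepsilon N)$ wedges in total.

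\paragraph{There are few blobs.}
In the $i$-th plane graph, contract each blob to a node, keeping the hub copies, and delete loops. From every maximal run of consecutive wedges of one blob around a hub copy, keep just one wedge. Call the resulting plane bipartite graph $B_i$. Apart from isolated edges, it has no facial walk of length two. So it has at most twice as many edges as nodes.

By Lemma~\ref{lem:move}, a clean tame blob cannot be adjacent to zero hubs or to just one. Here we use that two copies of one hub can be identified through their common face. So every clean tame blob is adjacent to exactly two hubs.

Let $a$ be the number of clean tame blobs, and let $o=\Oh(\varepsilon N)$ be the number of other nodes of $B_0$. The graph $B_0$ has between $2a$ and $2(a+o)$ edges. Hence all but $\Oh(o)$ of its edges belong to clean tame blobs of degree two. It has at least $a-o$ facial walks, of total length at most $4(a+o)$, so only $\Oh(o)$ of them are longer than four.

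If $a$ were much larger than $o$, some facial walk of length four would therefore run between two distinct clean tame blobs of degree two. Their union would be drawn in a disc with two hubs on its boundary, and the corners between the two blobs would belong to $T$. This contradicts Lemma~\ref{lem:move}(a). So there are $\Oh(\varepsilon N)$ blobs, and both $B_0$ and $B_1$ have $\Oh(\varepsilon N)$ edges.

\paragraph{Conclusion.}
Restrict both plane embeddings to a tame blob and its adjacent copies. If these are two copies of one hub, identify them through their common face. This gives two plane embeddings of the same graph, and hence a plane part. Over all tame blobs, we create at most one new corner per edge of $B_0$ and $B_1$, and $\Oh(1)$ further corners per blob.

We have obtained $\Oh(\varepsilon N)$ plane parts with $\Oh(\varepsilon N)$ marks in total. They contain $N-\Oh(\varepsilon N)$ wedges, whereas Lemma~\ref{lem:plane} allows only $\Oh(\varepsilon N)$. For small $\varepsilon$ this is a contradiction. Thus $N=\Oh(p)$.
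\end{proof}

\section{Bounded genus graphs}\label{sec:algo}

We now prove Theorem~\ref{thm:embedded}. By Lemma~\ref{lem:normal}, we may assume that the given embedding $\phi$ is normal. Let $R$ be its radial graph, and let $s=\Oh(g+h+k)$ be the bound of Theorem~\ref{thm:rigid}. We look for a set $T$ of at most $s$ edges of $R$ that has a suitable re-pairing.

\subsection{Re-pairing a given set}

The next proof tests connectivity with determinants, an idea of Bodlaender, Cygan, Kratsch, and Nederlof~\cite{BCKN}.

\begin{lemma}\label{lem:eval}
Given $T$ and $S$, one can find an $S$-admissible re-pairing of $T$ that fits $\Sigma$, or conclude that there is none, in time $2^{\Oh(|T|)}n^{\Oh(1)}$.
\end{lemma}

\begin{proof}
Fix the corners at $S$ as required, and take strands with respect to the remaining free flags. All admissible re-pairings have the same number of vertex orbits and the same number $\kappa$ of components. So their genus is determined by the number of faces. We count the admissible re-pairings with each number of faces that use only corners from a given list.

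At each vertex with free flags, choose a root flag, and call its wedge the root wedge. Let $L$ be the rational vector space with a basis vector $e_w$ for each nonroot wedge $w$, and put $e_w=0$ for root wedges. Let $\Lambda$ be the exterior algebra of $L$. To a possible corner $c$ between wedges $w$ and $w'$, assign an element of $\Lambda\otimes\Lambda$:
\[
y_c=\begin{cases}1\otimes1&\text{if $c$ contains a root flag},\\ (e_w-e_{w'})\otimes(e_w-e_{w'})&\text{otherwise}.\end{cases}
\]
These elements commute. A vertex is unbroken exactly when its corners that avoid the root flag form a spanning tree on its wedges. The top coefficient of $\prod_cy_c$ is the square of the determinant of a reduced incidence matrix. It is therefore $1$ if the re-pairing is admissible and $0$ otherwise.

We sum these products by dynamic programming, building the faces one at a time. A new face always starts with the least unused strand, in a fixed direction, so each re-pairing is generated once. A state records the set of used strands, the two end flags of the unfinished face, and the number of finished faces. There are $2^{\Oh(|T|)}$ states. Each holds a vector of dimension at most $4^{|T|}$ with integer entries of polynomial length.

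To count the orientable re-pairings, enumerate the signings of the flags that are reversed by $\theta$, $\sigma$, and the fixed corners. There are at most two choices per piece, so $2^{\Oh(|T|+1)}$ in all. For each signing, allow only corners between opposite signs. Every orientable admissible re-pairing is counted $2^\kappa$ times. Subtraction gives the number of nonorientable ones. This decides whether some re-pairing from the list fits $\Sigma$. To find one, remove corners from the list as long as the answer stays positive.
\end{proof}

\subsection{Types}

Fix a tree--cotree decomposition of $R$~\cite{Epp}. It gives a subgraph $C$ of the dual of $R$, consisting of a spanning tree and $h$ further edges, such that $\Sigma_\phi\setminus C$ is a disc. Label each edge of $R$ by the vector in $\F^h$ that records which fundamental cycles of $C$ cross it. The sum of the labels along a cycle determines its homology class. Color the nodes of $R$ with three colors: face, deletable vertex, and undeletable vertex.

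\begin{definition}[type]
The \emph{type} of $T\subseteq E(R)$ is the isomorphism class of the ribbon graph $T$, with its colors and labels.
\end{definition}

The free flags are the sides of the edges of $T$. Wedges and strands correspond to the corners of $T$ at vertex nodes and at face nodes, respectively. So an isomorphism between two sets of the same type carries re-pairings to re-pairings.

\begin{lemma}\label{lem:transfer}
Corresponding re-pairings of two sets of the same type have corresponding broken vertices, the same genus, and the same orientability.
\end{lemma}

\begin{proof}
The wedges and strands determine the broken vertices, and the change in the numbers of vertex orbits and of faces. It remains to consider the number of components and orientability.

Fix $\delta\in\F$. For a re-pairing $\phi'$ of $T$, we count the maps $x$ from flags to $\F$ whose value changes by $\delta$ under each of $\theta,\sigma,\phi'$. For $\delta=0$ there are $2^\kappa$ of them, where $\kappa$ is the number of components. For $\delta=1$ there is such a map exactly when $\phi'$ is orientable.

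First take any $x$ that obeys the rule for $\theta$ and $\sigma$. Let $W$ be the set of corners of $\phi$ at which the rule fails. Then $W$ has even degree at every node of $R$, and it determines $x$ up to an additive constant. Changing $x$ on the four flags of an edge of $G$ adds a face boundary of $R$ to $W$. Hence the sets $W$ that occur form one homology class, which depends only on $\phi$ and $\delta$. The type of $T$ therefore tells us which subsets of $T$ occur.

Given $W\subseteq T$, the values of $x$ on the free flags at a vertex are determined up to a constant. They change by $\delta$ along a wedge, and across a corner $c\in T$ they change by $\delta+1$ if $c\in W$ and by $\delta$ otherwise. So $W$ and the ribbon graph $T$ determine whether $x$ obeys the rule for $\phi'$. The counts thus agree for corresponding re-pairings.
\end{proof}

\subsection{Finding all types}

We first treat subgraphs of small width. The method follows the embedded dynamic programming of Dorn~\cite{Dorn}; see also~\cite{Bon}.

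\begin{lemma}\label{lem:dp}
Let $R'$ be a subgraph of $R$. Suppose we are given a rooted binary tree with leaf set $E(R')$ such that the edge set below each node has at most $t$ mixed corners in $R'$. Then in time $2^{\Oh(s+h+t)}n^{\Oh(1)}$ one can list a set of each type that occurs in $R'$ with at most $s$ edges.
\end{lemma}

\begin{proof}
Let $E'$ be the edge set below a node. Into each of its mixed corners, put a pendant \emph{marker} edge with a unique name and named sides. The \emph{$E'$-type} of $T\subseteq E'$ is the isomorphism class of $T$ together with the markers, respecting names, colors, and labels. It has a canonical form computable in polynomial time, because an isomorphism of connected ribbon graphs is determined by the image of one flag.

An isomorphism that respects the markers fixes every vertex shared with $E(R')\setminus E'$. At such a vertex, it keeps every edge of $T$ in the same interval between markers. Consequently, if the children of the node have edge sets $E_1$ and $E_2$, then the $E_i$-types of $T\cap E_i$ determine the $E'$-type of $T$. We can therefore compute one representative of each $E'$-type with at most $s$ edges, by combining the representatives at the children.

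It remains to count the $E'$-types. Extend each marker to the node of $C$ in a face of $R$ that lies in its corner. Repeatedly delete leaves of $C$ at which no marker ends. What remains is a union of $\Oh(h+t+1)$ paths, with the markers ending at endpoints of paths. Labels are constant on the edges crossed by any one path, and zero on edges that are not crossed.

Cutting along these paths gives a fixed polygon with $\Oh(h+t+1)$ sides, and cuts every edge of $T$ at most once. The boundary of the polygon, the markers, and $T$ form a plane graph with $\Oh(s+h+t+1)$ edges. Regard its components as colored rooted maps, with the boundary and the corners of the polygon distinguished. These maps determine the $E'$-type, since the gluing of the sides and their labels are fixed. By (P4), there are $2^{\Oh(s+h+t+1)}$ possibilities.
\end{proof}

To reach small width, we guess how $T$ meets a planarizing set. For a single planarizing set there may be too many choices. We construct many of them, spread so that some guess is cheap. Separators that meet an unknown pattern sparsely are also central to~\cite{Ned,MPP}.

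\begin{lemma}\label{lem:spread}
In time $2^{\Oh(s+h)}n^{\Oh(1)}$ one can list pairs $Y\subseteq Z\subseteq V(R)$, with $|Y|\le2s$ and $R-Z$ embedded with genus $0$, such that every set $T$ of at most $s$ edges satisfies $Z\cap V(T)=Y$ for some listed pair.
\end{lemma}

\begin{proof}
Let $m=|V(R)|$. We construct sets $Z_1,\dots,Z_m$. Let $w_j(v)$ be the number of sets among $Z_1,\dots,Z_j$ that contain $v$, and obtain $Z_{j+1}$ from Lemma~\ref{lem:planarize} with weights $w_j$. Then
\[
\|w_{j+1}\|_2^2=\|w_j\|_2^2+2w_j(Z_{j+1})+|Z_{j+1}|\le(\|w_j\|_2+3\sqrt h)^2+m.
\]
By induction, $\|w_j\|_2\le3j\sqrt h+\sqrt{jm}$. So the frequencies $q_v=w_m(v)/m$ satisfy $\|q\|_2\le3\sqrt h+1$.

Fix $T$, and consider the quantity
\[
\sum_{v\in Z_j}q_v+\sum_{v\in Z_j\cap V(T)}\ln(1/q_v).
\]
Its average over $j$ is $\|q\|_2^2+\sum_{v\in V(T)}q_v\ln(1/q_v)$, which is at most $\beta:=(3\sqrt h+1)^2+s$. It therefore suffices to take every $j$ with $\sum_{v\in Z_j}q_v\le\beta$, and to list all $Y\subseteq Z_j$ with $|Y|\le2s$ and $\prod_{v\in Y}q_v\ge e^{-\beta}$. For each such $j$, the number of these sets is at most
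\[
e^\beta\prod_{v\in Z_j}(1+q_v)\le e^{2\beta}.
\]
They are closed under taking subsets, so they can be listed in polynomial time per set.
\end{proof}

\subsection{Summary}

For every pair $(Y,Z)$ from Lemma~\ref{lem:spread}, compute breadth-first layers in each component of $R-Z$. For every residue modulo $2s+1$, let $R'$ be obtained from $R$ by deleting $Z\setminus Y$ and the layers with that residue. Every set of at most $s$ edges survives in one of these graphs.

By (P2), $R'-Y$ has treewidth $\Oh(s+1)$. By Corollary~\ref{cor:split}, splitting $R'$ at $\Oh(s+h)$ corners at $Y$ gives a plane graph. Its treewidth is $\Oh(s+h+1)$, as it has only $\Oh(s+h)$ nodes outside $R'-Y$. Apply (P3) to it. Undoing the splitting adds $\Oh(s+h)$ mixed corners, so Lemma~\ref{lem:dp} applies to $R'$ with $t=\Oh(s+h+1)$.

In total time $2^{\Oh(s+h)}n^{\Oh(1)}$ we thus list a set of every type that occurs in $R$ with at most $s$ edges. For each listed $T$, and each set $S$ of at most $k$ deletable vertices of $T$, we run Lemma~\ref{lem:eval}. Any re-pairing found gives an embedding of $G-S$ in $\Sigma$. If a solution exists, then one is found, by Theorem~\ref{thm:rigid} and Lemma~\ref{lem:transfer}. This proves Theorem~\ref{thm:embedded}.

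\section{Disjoint deletion sets}\label{sec:four}

We now prove Theorem~\ref{thm:four}. Let $X_1,\dots,X_4$ be the deletion sets, and let $X$ be their union. We may assume that $G$ is connected. Let $h$ be its genus, and let $\phi$ be a normal embedding of genus $h$. We first replace $G$ by a model with $\Oh(g+h+k)$ edges, and then combine four embeddings of this model into one.

\subsection{A small model}

Apply Theorem~\ref{thm:rigid} to each $X_i$, and let $T$ be the union of the four sets of corners. Then $|T|=\Oh(g+h+k)$, and for each $i$ there is a re-pairing $\phi_i$ of $T$ that has genus at most $g$ and breaks only vertices of $X_i$. If $T$ is empty, then $h\le g$ and we are done.

A piece with $d$ wedges and Euler characteristic $\chi$ is homeomorphic to the thickening of a connected subcubic ribbon graph with $\Oh(d+1-\chi)$ edges, which has a pendant edge for each wedge. Replace each piece by such a \emph{spine}, and attach the pendant edges to the corresponding vertices. Call the resulting graph $Q$. There are at most $|T|$ pieces, and their Euler characteristics sum to at least $2-h-|T|$. So $Q$ has $m=\Oh(g+h+k)$ edges.

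The re-pairings of $T$ correspond to the pairings of $Q$ that keep the prescribed corners at the spine nodes, and corresponding pairings have homeomorphic surfaces. In particular, $\phi_i$ induces an embedding of $Q-X_i$ of genus at most $g$.

\subsection{Combining the four embeddings}

Let $r$ be a large constant. By Lemma~\ref{lem:planarize} and (P1), there is a set $Z$ of $\Oh(\sqrt{gm}+m/\sqrt r)$ nodes such that every component of $Q-X-Z$ has at most $r$ nodes.

Let $a$ be the number of these components that have a neighbor in each of the four sets $X_i$. Contract them in $Q-X_1$. We obtain a simple bipartite minor of genus at most $g$ with at most $a+3k$ nodes and at least $3a$ edges. Hence $a\le6k+2g$. Let $W$ consist of $Z$, the nodes in $X$, and all nodes of these $a$ components.

Every component of $Q-W$ has no neighbor in some $X_i$; give color $i$ to all edges incident with it. Every edge with both ends in $W$ also avoids some $X_i$; give it color $i$. Embed the subgraph of color $i$ according to $\phi_i$. The disjoint union of these four embeddings has genus at most $4g$.

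All edges at a node outside $W$ have the same color. So such a node occurs only once in the union, and if it is a spine node, it has its prescribed corners. For each node of $W$, identify its at most four copies. Each identification raises the genus by at most two. For a spine node of $W$, also restore its at most three prescribed corners, which changes the number of faces by at most three. The result corresponds to an embedding of $G$. Therefore
\[
h\le4g+9|W|=\Oh\bigl(r(g+k)+\sqrt{gm}+m/\sqrt r\bigr).
\]
Recall that $m=\Oh(g+h+k)$, and choose $r$ so that the last term contributes at most $(g+h+k)/2$. Then $h=\Oh\bigl(g+k+\sqrt{g(g+h+k)}\bigr)$, and hence $h=\Oh(g+k)$. This proves Theorem~\ref{thm:four}.

\section{Conclusions}

We have shown that \GVD{} is single-exponential in $g+k$, for orientable and nonorientable surfaces alike. We have made no attempt to optimize the constants, and both the base of the exponent and the degree of the polynomial are large. We close with two questions.

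First, can the problem be solved in time $2^{\Oh(g+k)}n$? Our algorithm loses polynomial factors in the search for folds, in the construction of the planarizing sets, and in the nested compression.

Second, is a linear exponent necessary? The lower bounds in~\cite{KP,Pil} assume the Exponential Time Hypothesis, whose refutation has recently been reported (see~\cite{Tsur}), so we make no claim of optimality. It would be interesting to know whether the orientable genus can be computed in time $2^{o(g)}n^{\Oh(1)}$.

\begin{thebibliography}{99}
\bibitem{Bak} B.~S. Baker. Approximation algorithms for NP-complete problems on planar graphs. \emph{J. ACM} 41, 1994.
\bibitem{BCKN} H.~L. Bodlaender, M. Cygan, S. Kratsch, and J. Nederlof. Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth. \emph{Inform. and Comput.} 243, 2015.
\bibitem{Bon} P. Bonsma. Surface split decompositions and subgraph isomorphism in graphs on surfaces. STACS 2012.
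\bibitem{DT} G. Di Battista and R. Tamassia. On-line planarity testing. \emph{SIAM J. Comput.} 25, 1996.
\bibitem{DV} H.~N. Djidjev and S.~M. Venkatesan. Planarization of graphs embedded on surfaces. WG 1995.
\bibitem{Dorn} F. Dorn. Planar subgraph isomorphism revisited. STACS 2010.
\bibitem{Epp} D. Eppstein. Dynamic generators of topologically embedded graphs. SODA 2003.
\bibitem{FLMS} F.~V. Fomin, D. Lokshtanov, N. Misra, and S. Saurabh. Planar $\mathcal F$-deletion: approximation, kernelization and optimal FPT algorithms. FOCS 2012.
\bibitem{GSW} M. Gorsky, M.~T. Seweryn, and S. Wiederrecht. The price of homogeneity is polynomial. arXiv:2602.01882.
\bibitem{JLS} B.~M.~P. Jansen, D. Lokshtanov, and S. Saurabh. A near-optimal planarization algorithm. SODA 2014.
\bibitem{Kaw} K. Kawarabayashi. Planarity allowing few error vertices in linear time. FOCS 2009.
\bibitem{KMR} K. Kawarabayashi, B. Mohar, and B. Reed. A simpler linear time algorithm for embedding graphs into an arbitrary surface and the genus of graphs of bounded tree-width. FOCS 2008.
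\bibitem{Kim} E.~J. Kim, A. Langer, C. Paul, F. Reidl, P. Rossmanith, I. Sau, and S. Sikdar. Linear kernels and single-exponential algorithms via protrusion decompositions. \emph{ACM Trans. Algorithms} 12, 2016.
\bibitem{KP} T. Kociumaka and M. Pilipczuk. Deleting vertices to graphs of bounded genus. \emph{Algorithmica} 81, 2019. arXiv:1706.04065.
\bibitem{LT} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. \emph{SIAM J. Comput.} 9, 1980.
\bibitem{MPP} D. Marx, M. Pilipczuk, and M. Pilipczuk. Pattern-sparse tree decompositions in $H$-minor-free graphs. Preprint, 2025.
\bibitem{MS} D. Marx and I. Schlotter. Obtaining a planar graph by vertex deletion. \emph{Algorithmica} 62, 2012.
\bibitem{Moh} B. Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. \emph{SIAM J. Discrete Math.} 12, 1999.
\bibitem{MR} B. Mohar and N. Robertson. Flexibility of polyhedral embeddings of graphs in surfaces. \emph{J. Combin. Theory Ser. B} 83, 2001.
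\bibitem{MT} B. Mohar and C. Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.
\bibitem{MSST} L. Morelle, I. Sau, G. Stamoulis, and D.~M. Thilikos. Faster parameterized algorithms for modification problems to minor-closed classes. arXiv:2210.02167.
\bibitem{MST} L. Morelle, I. Sau, and D.~M. Thilikos. Graph modification of bounded size to minor-closed classes as fast as vertex deletion. arXiv:2504.16803.
\bibitem{Ned} J. Nederlof. Detecting and counting small patterns in planar graphs in subexponential parameterized time. STOC 2020.
\bibitem{Pil} M. Pilipczuk. A tight lower bound for Vertex Planarization on graphs of bounded treewidth. arXiv:1511.08283.
\bibitem{RSV} B. Reed, K. Smith, and A. Vetta. Finding odd cycle transversals. \emph{Oper. Res. Lett.} 32, 2004.
\bibitem{RS3} N. Robertson and P.~D. Seymour. Graph minors. III. Planar tree-width. \emph{J. Combin. Theory Ser. B} 36, 1984.
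\bibitem{SST} I. Sau, G. Stamoulis, and D.~M. Thilikos. $k$-apices of minor-closed graph classes. II. Parameterized algorithms. arXiv:2004.12692.
\bibitem{ST} P.~D. Seymour and R. Thomas. Call routing and the ratcatcher. \emph{Combinatorica} 14, 1994.
\bibitem{Tho} C. Thomassen. The graph genus problem is NP-complete. \emph{J. Algorithms} 10, 1989.
\bibitem{Tsur} D. Tsur. Subexponential parameterized algorithms for graph modification problems. arXiv:2612.04656.
\bibitem{Tut63} W.~T. Tutte. A census of planar maps. \emph{Canad. J. Math.} 15, 1963.
\bibitem{Tut66} W.~T. Tutte. \emph{Connectivity in Graphs}. University of Toronto Press, 1966.
\bibitem{Whi} H. Whitney. Congruent graphs and the connectivity of graphs. \emph{Amer. J. Math.} 54, 1932.
\end{thebibliography}

\end{document}
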